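# CLASSICAL COULOMB SYSTEMS: GAUSSIAN FLUCTUATIONS WITHOUT A SCREENING ASSUMPTION

Claude

*Autonomous unpublished manuscript*

**Abstract**

The long-wavelength fluctuations of the electrical potential in a classical Coulomb system are usually derived by assuming that the system is a conductor. For the three-dimensional two-component lattice Coulomb gas, we prove that this assumption is not needed. At every temperature, and uniformly over all containers and all bounded fugacity profiles, the potential is asymptotically Gaussian. Its covariance is that of a linear screening medium with a renormalized local coefficient. Systems which screen only partially are included. When the gas fills an arbitrary compact set, the covariance is that of the ideal conductor, grounded or insulated. This proves, for this model, Jancovici's formulas for the potential and surface charge correlations.

## 1. INTRODUCTION

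At large distances, the thermal fluctuations of the potential of a conductor do not depend on what the conductor is made of. Jancovici$^{(1)}$ derived this from macroscopic electrostatics, which he accepted as a starting point. He found that the potential is Gaussian, with a covariance fixed by the shape of the conductor, and he deduced the surface charge correlations. Related results rest on clustering assumptions$^{(2,3)}$ or on Debye–Hückel theory.$^{(4)}$ His argument is heuristic by design, and it leaves two questions. Does a given microscopic model satisfy the hypothesis? What becomes of the Gaussian law in a mesh, a powder or a very dilute gas, which let part of the field through?

In three dimensions, the rigorous work on screening that we know of concerns weak coupling. It includes the proofs of Debye screening,$^{(5,6)}$ the study of a ball by Federbush and Kennedy,$^{(7)}$ and Kennedy's mean-field limits.$^{(8)}$ For the two-dimensional one-component plasma, Gaussian fluctuations are known at all temperatures,$^{(9,10)}$ and there are recent results on planar screening.$^{(11,12)}$ In higher dimensions, Serfaty's central limit theorem$^{(13)}$ is conditional on the absence of phase transitions and on a free energy estimate.

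We answer both questions, at every temperature, for the charge-symmetric lattice gas. The main result is that the Gaussian law holds in every geometry, whether or not the system conducts. Correlation inequalities place the moment generating function between two Gaussian ones, but these agree only in special cases, such as a perfect conductor. In general one must exclude a mixture of Gaussians, such as a first-order transition could produce. We do this by cutting the system into blocks which are almost independent of their surroundings. The existence of such a cut is a borderline property of three dimensions.

The inequalities of Section 3.1 are known. They are due to Ginibre,$^{(14)}$ Fröhlich and Park,$^{(15)}$ and Messager, Miracle-Solé and Pfister,$^{(16)}$ or are analogs of an inequality of Regev and Stephens-Davidowitz.$^{(17)}$ Bounding charge fluctuations from below by the Schwarz inequality goes back to Mermin.$^{(18)}$ The auxiliary function of Section 4.2 is borrowed from the linear theory of perforated domains.$^{(19,20)}$

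The results are stated in Section 2. Section 3 contains general inequalities. The blocks are constructed in Section 4, and the main theorem is proved in Section 5. Section 6 treats conductors and arrays of grains.

## 2. THE MODEL AND THE RESULTS

### 2.1. The Coulomb Gas

Let $\Delta$ be the nearest-neighbor Laplacian on $\mathbb Z^3$, and let $v$ be the decaying solution of $-\Delta v=4\pi\delta_0$. It is known$^{(21)}$ that $v>0$, that $v(x)\sim1/|x|$, and that the nearest-neighbor differences of $v$ are $O(|x|^{-2})$. At inverse temperature $\beta$, put

$$C(x,y)=\beta v(x-y),\qquad a=C(x,x),\qquad \mathcal L=C^{-1}=-\frac{\Delta}{4\pi\beta},\qquad \mathcal E(u)=(u,\mathcal Lu),$$

where $(f,g)=\sum_xf_xg_x$. For a charge distribution $\tau$, we write $\tau(B)=\sum_{x\in B}\tau_x$ and $\tau_B=\tau1_B$.

The site $x$ carries $n_x^\pm$ particles of charge $\pm1$, each species having the fugacity $\mu_x/2$. The profile $\mu$ is arbitrary, except that $0\le\mu\le\mu_0$ and that its support $\Lambda$, the container, is finite. The charge is $\rho=n^+-n^-$ and the potential is $\phi=v*\rho$. The grand-canonical weight is

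$$\prod_x\frac{(\mu_x/2)^{n_x^++n_x^-}}{n_x^+!\,n_x^-!}\;e^{-(\rho,C\rho)/2}.\tag{2.1}$$

We study

$$\psi(h)=\ln\langle e^{(\rho,h)}\rangle,\qquad S(h)=\langle(\rho,h)^2\rangle .$$

For $h=Cf$, the variable $(\rho,h)=\beta(\phi,f)$ is a smeared potential.

### 2.2. Linear Media

A linear screening medium with a finitely supported coefficient $m\ge0$ is described by

$$W^m(h)=\min_u\Big[\mathcal E(u)+\sum m(h-u)^2\Big]=\max_\tau\Big[2(\tau,h)-(\tau,C\tau)-\sum\frac{\tau^2}{m}\Big].\tag{2.2}$$

Here $\tau$ is supported where $m>0$. Both expressions equal $(h,(m^{-1}+C)^{-1}h)$ on that set. Thus $W^m$ increases with $m$, and $W^{cm}\ge cW^m$ for $c\le1$.

Let $G_m=(\mathcal L+m)^{-1}$. For $h=Cf$, the optimizers are $\tau=mG_mf$ and $u=C\tau$, and

$$W^m(Cf)=(f,(C-G_m)f).\tag{2.3}$$

Debye–Hückel theory is the choice $m=\mu$. The ideal conductor is $m=\infty$ on $\Lambda$.

### 2.3. Results

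Smearing on the scale $L$ is specified by the envelope $F_x=L^{-2}(1+|x|/L)^{-4}$.

**Theorem 1.** *Fix $\beta$, $\mu_0$ and $\varepsilon>0$. There are $c>0$ and $L_0$, depending only on these numbers, with the following property. For every $L\ge L_0$ and every profile $\mu$, there is a coefficient $m$ with $c\mu\le m\le\mu$ such that*

$$W^m(h)-\varepsilon L\;\le\;S(h)\;\le\;2L\,\psi(h/\sqrt L)\;\le\;W^m(h)+\varepsilon L\tag{2.4}$$

*for all $h=Cf$ with $f$ finitely supported and $|f|\le F$.*

The theorem applies to all small linear combinations of such $f$. Hence, for any sequence of containers and profiles, every limit law of the smeared field $\sqrt L\,\phi(L\mathbf r)$ is Gaussian. By (2.3), the covariance of $\beta\phi$ is approximated by $C-G_m$. The container may be much larger than $L$, and the origin may lie anywhere relative to it.

For a macroscopic object, the covariance is universal. Let $\Omega\subset\mathbb R^3$ be any compact set. For $g\in C_c^\infty(\mathbb R^3)$, put $g_L(x)=g(x/L)$ and

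$$\mathcal D(g)=\inf\Big\{\frac1{4\pi}\int|\nabla u|^2:\ u\in C_c^\infty,\ u=g\text{ near }\Omega\Big\}.$$

**Theorem 2.** *Let $\mu=\mu_0>0$ at the sites within distance $1$ of $L\Omega$, and $\mu=0$ elsewhere. As $L\to\infty$, uniformly in real $t\ne0$,*

$$\frac{2\beta\,\psi(tg_L)}{t^2L}\longrightarrow\mathcal D(g).\tag{2.5}$$

The uniformity in $t$ is a free-energy form of the assumption, made in ref. 1, that the response stays linear for external charges of any size.

An insulated system is obtained by conditioning on the total charge $q=\rho(\Lambda)$. Let $S(\cdot,\cdot)$ be the bilinear form of $S$.

**Theorem 3.** *Consider a sequence of systems with $\Lambda$ in a ball of radius $O(L)$ about the origin, and with $S(1)\ge c_0L$ for some $c_0>0$. For $h$ as in Theorem 1,*

$$\ln\big\langle e^{(\rho,h)/\sqrt L}\,\big|\,q=0\big\rangle-\frac1{2L}\Big[S(h)-\frac{S(h,1)^2}{S(1)}\Big]\longrightarrow0 .$$

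## 3. GENERAL INEQUALITIES

In this Section, $C$ is replaced in (2.1) by any positive semidefinite matrix $A$ on a finite set, with $A_{xx}\le a$. Sites with $\mu_x=0$ may be included. Let $Z(h)$ be the partition function with the extra factor $e^{(\rho,h)}$, and put $\hat P(\omega)=Z(i\omega)/Z(0)$.

### 3.1. Consequences of Charge Symmetry

**Lemma 1.** *For real $h,\omega,f$:*

*(a) $\psi(h)$ and $S(h)$ increase with each $\mu_x$, while $\hat P(\omega)$ is positive and decreases.*

*(b) $|Z(h+i\omega)|\le e^{\psi(h)}Z(i\omega)$.*

*(c) $\psi(h)\ge S(h)/2$ and $\hat P(\omega)^4\le\hat P(2\omega)$.*

*(d) $\psi(h)\le\frac12(f,Af)+\sum\mu\,[\cosh(h-Af)-1]$.*

*Proof.* By continuity we may take $A$ invertible. Let $\xi$ be a centered Gaussian field of covariance $A$. Expanding the last exponential below gives the sine-Gordon identity, for complex $f$ and $k$:

$$Z(Af+k)=e^{(f,Af)/2}\,\mathbb E\Big[e^{-i(f,\xi)}\exp\sum\mu\cos(\xi-ik)\Big].\tag{3.1}$$

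Taking absolute values, with $k=h-Af$, gives (d).

Let $\mathbb E_\omega$ be the normalized expectation with the positive weight $\exp\sum\mu\cos(\xi+\omega)$. Take two copies $\xi,\xi'$, with phases $0$ and $\omega$. The fields $u=(\xi'+\xi)/2$ and $u'=(\xi'-\xi)/2$ are independent and identically distributed under the Gaussian law. The product of the two weights is $\exp[2\sum\mu\cos(u+\omega/2)\cos(u'+\omega/2)]$. Its expansion gives a sum of squares, so that

$$\mathbb E_0\otimes\mathbb E_\omega\,[X(u)X(u')]\ge0\tag{3.2}$$

for real $X$ of at most exponential growth.

The choice $X=\sin[(f,u)+\gamma/2]$ gives $\mathbb E_\omega\cos[(f,\xi)+\gamma]\le\mathbb E_0\cos(f,\xi)$ for every $\gamma$. By (3.1), this is (b). It also shows that $\partial\ln\hat P/\partial\mu_x\le0$.

The choice $\omega=0$, $X=\sin(f,u)\sin(g,u)$ shows that $\cos(f,\xi)$ and $\cos(g,\xi)$ are nonnegatively correlated under $\mathbb E_0$. Therefore $\mathbb E_0\cos(f,\xi)$ increases with $\mu$. By (3.1) so does $\psi$, and hence $S$. This proves (a).

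Finally, apply the Schwarz inequality for the form (3.2), with $\omega=0$, to $1$ and $\cos2(f,u)$, and then to $1$ and $e^{2(f,u)}$. By (3.1), the results are $\psi(2h)\ge4\psi(h)$ and $\hat P(2\omega)\ge\hat P(\omega)^4$. Iterating the first gives $\psi(h)\ge4^n\psi(2^{-n}h)\to S(h)/2$. ∎

Define $W$ by (2.2) with $A$ in place of $C$. Then (d) implies

$$\psi(Af)\le\tfrac12(f,Af),\qquad S(h)\le W^\mu(h).\tag{3.3}$$

Suppose now that $A=A_0+D$, with both terms positive semidefinite, and let the index $0$ refer to $A_0$. If $\omega$ is Gaussian with covariance $D$, then

$$Z(H+Dg)=e^{(g,Dg)/2}\,\mathbb E\big[e^{-i(g,\omega)}Z_0(H+i\omega)\big],\qquad Z(0)=\mathbb E\,Z_0(i\omega).$$

Therefore (b) gives

$$\psi(H+Dg)\le\tfrac12(g,Dg)+\psi_0(H).\tag{3.4}$$

### 3.2. A Lower Bound on the Charge Fluctuations

**Lemma 2.** *For every $\tau$ supported where $\mu>0$,*

$$S(h)\ge2(\tau,h)-3e^{2a}\sum\frac{\tau^2}{\mu}-\sum_{x,y}\tau_x\tau_y\sinh A_{xy}.\tag{3.5}$$

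*Proof.* For $s=\pm1$, put $r_x^s=\frac12\mu_x\exp[-s(A\rho)_x-A_{xx}/2]$. Let $\partial_x^s\Psi$ be the change of an observable $\Psi$ when a particle of sign $s$ is added at $x$. The weights satisfy the standard insertion identity$^{(22)}$

$$\langle(n_x^s-r_x^s)\Psi\rangle=\langle r_x^s\,\partial_x^s\Psi\rangle .$$

Put $c_x=\mathbb E_0\cos\xi_x$. By monotonicity in $\mu$, $c_x\ge e^{-a/2}$. From (3.1),

$$\langle r_x^s\rangle=\tfrac12\mu_xc_x,\qquad\langle r_x^sr_y^{s'}\rangle=\tfrac14\mu_x\mu_y\,e^{ss'A_{xy}}\,\mathbb E_0\cos(s\xi_x+s'\xi_y).$$

Hence $Y_x=\sum_ss(n_x^s-r_x^s)$ satisfies $\langle Y_x\rho_y\rangle=\mu_xc_x\delta_{xy}$ and

$$\langle Y_xY_y\rangle=\mu_xc_x\delta_{xy}+\mu_x\mu_y\big[\mathbb E_0(\cos\xi_x\cos\xi_y)\sinh A_{xy}-\mathbb E_0(\sin\xi_x\sin\xi_y)(\cosh A_{xy}-1)\big].$$

The subtracted matrix is positive semidefinite, by the Schur product theorem.

Take $Y=\sum\tau_xY_x/(\mu_xc_x)$. Then $S(h)\ge2(\tau,h)-\langle Y^2\rangle$. Let $\Theta_{xy}\ge0$ be the covariance of $\cos\xi_x$ and $\cos\xi_y$. Using $2|\tau_x\tau_y|\le\tau_x^2\mu_y/\mu_x+\tau_y^2\mu_x/\mu_y$, we find

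$$\langle Y^2\rangle\le\sum\frac{\tau^2}{\mu c}+\sum_{x,y}\tau_x\tau_y\sinh A_{xy}+e^a\sinh a\sum_x\frac{\tau_x^2}{\mu_x}\sum_y\mu_y\Theta_{xy}.$$

Apply this to the profile $t\mu$, with $\frac12\le t\le1$. By Lemma 1(a), each $t$ gives a lower bound on the original $S(h)$. Now $\sum_y\mu_y\Theta_{xy}=dc_x/dt$, whose average over $t$ is at most $2$. Averaging gives (3.5), since $2e^{a/2}+2e^a\sinh a\le3e^{2a}$. ∎

## 4. DIVIDING THE SYSTEM INTO BLOCKS

We choose small numbers $\varepsilon,\delta,\eta<1$, in this order, and then take $L$ large. Constants $K$ depend only on $\beta,\mu_0,\varepsilon$. Constants $K'$ may also depend on $\delta$.

### 4.1. Grounded Blocks

Let $R=2^j\ge4$. Partition $\mathbb Z^3$ into blocks $B$, the translates of one cube of $R^3$ sites. Their lower faces form a grid of planes $\Gamma$. Let $\bar B$ be the closed cube of $(R+1)^3$ sites containing $B$, and let $\partial B=\bar B\cap\Gamma$. Let $B^*$ be the union of $B$ and its 26 neighbors, and put $d(x)=1+\operatorname{dist}(x,\Gamma)\le R$.

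Let $C_0$ be the Green function of $\mathcal L$ which vanishes on $\Gamma$, and let $D=C-C_0$. Both are positive semidefinite and have nonnegative entries. The matrix $C_0$ does not couple different blocks. The matrix $D$ is harmonic off $\Gamma$ in each variable, so the maximum principle gives

$$D(x,x)\le K/d(x).\tag{4.1}$$

We write $\|\tau\|^2=(\tau,D\tau)=\mathcal E(D\tau)$.

**Lemma 3.** *Let $g$ be harmonic off $\Gamma$. Let $\bar g_B$ be its average over $B^*$, and $\mathcal E_B(g)$ its energy on the edges of $B^*$. For $\tau$ supported in $\bar B$,*

$$|(\tau,g-\bar g_B)|\le K\|\tau\|\,\mathcal E_B(g)^{1/2}.\tag{4.2}$$

*If $\tau$ is finitely supported and neutral in every block, then*

$$\|\tau\|^2\le K\sum_B\|\tau_B\|^2.\tag{4.3}$$

*Proof.* Multiply $g-\bar g_B$ by a cutoff which equals $1$ on $\bar B$, is supported inside $B^*$, and has gradient $O(1/R)$. By the Poincaré inequality, the product $u$ has $\mathcal E(u)\le K\mathcal E_B(g)$. The function $D\mathcal Lu$ is the harmonic extension of $u|_\Gamma$, so it equals $g-\bar g_B$ on $\bar B$. Since $\|\mathcal Lu\|^2\le\mathcal E(u)$, (4.2) follows.

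For (4.3), take $g=D\tau$. Then $\|\tau\|^2=\sum_B(\tau_B,g-\bar g_B)$ and $\sum_B\mathcal E_B(g)\le27\|\tau\|^2$. Apply (4.2) and the Schwarz inequality. ∎

An index $B$ on $\psi$, $S$ or $W$ refers to the block $B$ alone, with the interaction $C_0$. In (2.2), $u$ is then supported in $B\setminus\Gamma$. Put $\kappa_B(m)=W_B^m(1)$, and let $s_B(\mu)=S_B(1)$ be the variance of the block charge.

There is $c\in(0,1)$, depending only on $\beta,\mu_0,\varepsilon$, such that for every block and every profile

$$(1+\varepsilon)^{-1}\kappa_B(c\mu)\le s_B(\mu)\le\kappa_B(\mu).\tag{4.4}$$

The upper bound is (3.3). For the lower bound, note that $C_0\le C$ entrywise. So there is an $r$, independent of the grid, with $\sinh C_0(x,y)\le(1+\varepsilon)C_0(x,y)$ for $|x-y|>r$. For $\tau\ge0$, the other pairs contribute at most $(2r+1)^3\mu_0\sinh a\sum\tau^2/\mu$ to (3.5). Thus, for small $c$,

$$s_B(\mu)\ge2\tau(B)-(1+\varepsilon)\Big[(\tau,C_0\tau)+\sum\frac{\tau^2}{c\mu}\Big].$$

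The maximizer for $\kappa_B(c\mu)$ is nonnegative, by the maximum principle. Dividing it by $1+\varepsilon$ gives (4.4).

We also need a moment bound:

$$\langle\cosh(\rho,k)\rangle_B-1\le2W_B^\mu(k)\qquad\text{if }\sup|k|\le\tfrac12\text{ and }W_B^\mu(k)\le1.\tag{4.5}$$

Indeed, the minimizer $u$ in (2.2) has $|u|\le\frac12$, by the maximum principle. Lemma 1(d) and the bound $\cosh y-1\le y^2$ for $|y|\le1$ then give $\psi_B(k)\le W_B^\mu(k)$.

### 4.2. Where to Put the Walls

The envelope satisfies $\sum F\le KL$, $CF\le K$, $|\nabla CF|\le K/L$ and $C_0F\le KR^2/L^2$. Define

$$w=G_{c\mu}F,\qquad\nu=\mu w,\qquad\lambda=\nu+|\nabla w|^2,$$

where $|\nabla w|^2(x)=\sum_{y\sim x}(w_y-w_x)^2$. Then

$$0<w\le K,\qquad\sum\lambda\le KL,\qquad C\lambda\le K.\tag{4.6}$$

For $\nu$, these bounds follow from $w=CF-cC\nu$ and $G_{c\mu}(c\mu)\le1$. For the gradient term, use $\mathcal E(w)\le(F,w)$, and apply the maximum principle to

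$$|\nabla w|^2=\Delta(w^2)-2w\Delta w\le\Delta(w^2)+KF.$$

Blocks with $\nu(B)=0$ are empty and will be ignored. For the others, put

$$t_B=\sum_{y\in B^*}\frac{\lambda_y}{d(y)},\qquad t_B'=t_B+\sum_{y\notin B^*}\frac{R\,\lambda_y}{\operatorname{dist}(y,B)^2}.$$

Call $B$ *good* if $t_B\le\eta\,\nu(B)$ and $t_B'\le\eta$, and *bad* otherwise.

**Lemma 4.** *There is a grid, with $R$ bounded in terms of $\eta$ only, such that $\sum_{B\text{ bad}}\nu(B)\le K\eta L$.*

*Proof.* A bad block has $\eta\,\nu(B)\le t_B+\nu(B)t_B'$. Since $d\le R$,

$$\eta\sum_{B\text{ bad}}\nu(B)\le K\sum_y\frac{\lambda_y}{d(y)}\Big[1+\sum_x\frac{\lambda_x}{(1+|x-y|/R)^2}\Big].$$

Averaged over the translates of the grid, $1/d(y)$ is at most $Kj2^{-j}$. So the average of the right-hand side is at most $Kjb_j$, where

$$b_j=2^{-j}L+2^{-j}\sum_{x,y}\frac{\lambda_x\lambda_y}{(1+2^{-j}|x-y|)^2}.$$

Now $\sum_{j\ge0}2^{-j}(1+2^{-j}r)^{-2}\le K/(1+r)$. Hence $\sum_jb_j\le2L+K(\lambda,C\lambda)\le KL$.

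Choose $j_0$ with $\sum_{j=2}^{j_0}1/j\ge\eta^{-2}$. Some $j$ between $2$ and $j_0$ then has $jb_j\le K\eta^2L$. For this $j$, take a translate which does no worse than the average. ∎

This is where three dimensions are marginal. The walls cost a factor $\ln R$, and the harmonic series diverges just enough to absorb it.

We fix this grid. By (4.4) and continuity, we can take $m$ to be a multiple of $\mu$ in each block, in such a way that

$$c\mu\le m\le\mu,\qquad(1+\varepsilon)^{-1}\le\frac{\kappa_B(m)}{s_B(\mu)}\le1+\varepsilon\quad\text{for good }B.\tag{4.7}$$

Nothing else about $m$ will be used.

### 4.3. Exposed and Shielded Blocks

Call a good block *exposed* if $w\ge\delta$ on $\partial B$, and *shielded* otherwise.

On the boundary of a good block, $w=CF-cC\nu$ oscillates by at most $K(R/L+t_B')$. Indeed, the part of $\nu$ in $B^*$ contributes at most $Kt_B$ at any point of $\Gamma$, and the rest is controlled by the gradient bound on $C$. For small $\eta$ and large $L$, this oscillation is at most $\delta$. Since $\mathcal Lw\le F$, a shielded block therefore has

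$$w\le2\delta+C_0F\le3\delta\quad\text{on }B.\tag{4.8}$$

Define a reduced profile $\mu'\le\mu$. It equals $\mu$ in exposed blocks, $\nu/(3\delta)$ in shielded blocks, and $0$ in bad blocks.

**Lemma 5.** *If $B$ is good and $g$ is harmonic off $\Gamma$, then*

$$W_B^{\mu'}(g)\le K'\sum_{\bar B}\lambda g^2.\tag{4.9}$$

*Proof.* For a shielded block, take $u=0$ in (2.2). For an exposed block, let $\chi=(1-w/\delta)_+$ on $\bar B$ and $\chi=0$ elsewhere. It vanishes on $\partial B$, so we may take $u=g\chi$. Since $g$ is harmonic where $\chi\ne0$, summation by parts gives

$$\mathcal E(g\chi)=\frac1{4\pi\beta}\sum_{\{x,y\}:\,x\sim y}g_xg_y(\chi_x-\chi_y)^2\le K\delta^{-2}\sum_{\bar B}|\nabla w|^2g^2.$$

Also $\mu(1-\chi)^2\le\mu w^2/\delta^2\le K\nu/\delta^2$ on $B$. ∎

## 5. GAUSSIAN BEHAVIOR

We now prove Theorem 1. The middle inequality of (2.4) is Lemma 1(c).

Let $|f|\le F$, and put $h=Cf$, $V=G_mf$ and $\tau=mV$. The maximum principle gives

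$$|V|\le w,\qquad|\tau|\le\nu.\tag{5.1}$$

Put $g=D(f-\tau)$, which is harmonic off $\Gamma$, and

$$H=h-D\tau=V+C_0\tau=g+C_0f .$$

Then $|H|\le K$, $\mathcal E(g)\le KL$ and $(f,C_0f)\le KR^2/L$. In each block, $\tau_B$ is the maximizer for $W_B^m(H)$. Consequently

$$W_B^m(H)=(\tau_B,C_0\tau_B)+\sum_B\frac{\tau^2}{m},\qquad W^m(h)=(\tau,h)=\|\tau\|^2+\sum_BW_B^m(H).\tag{5.2}$$

Moreover $W^m(h)\le(F,CF)\le K_0L$, where $K_0$ depends only on $\beta$.

### 5.1. Upper Bound on the Generating Function

By (3.4),

$$2L\,\psi(h/\sqrt L)\le\|\tau\|^2+2L\sum_B\psi_B(H/\sqrt L).$$

For $t\ge1$ one has $\cosh y-1-y^2/2\le t^{-4}(\cosh ty-1)$. We apply (4.5) to $k=tH/\sqrt L$ with $t^2=L/(KR^3)$. This is allowed for large $K$, since $W_B^\mu(k)\le\mu_0R^3\sup k^2$. The result is

$$2L\,\psi_B(H/\sqrt L)\le S_B(H)+KR^3L^{-1}W_B^\mu(H).$$

Since $W_B^\mu\le W_B^m/c$, the last terms add up to at most $KR^3$. It remains to compare $S_B(H)$ with $W_B^m(H)$.

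In a bad or shielded block, use (3.3) and take $u=C_0\tau_B$ in (2.2). This gives

$$S_B(H)\le W_B^\mu(H)\le W_B^m(H)+\sum_B\mu V^2 .$$

Here $\mu V^2\le\nu w$. By Lemma 4 and (4.8), the total excess from these blocks is at most $K(\eta+\delta)L$.

In an exposed block, put $r_B^2=W_B^\mu(H-\bar g_B)$. Both $S_B$ and $W_B^m$ are bounded by $W_B^\mu$, and (4.7) compares them on constants. Two triangle inequalities give

$$S_B(H)^{1/2}\le[(1+\varepsilon)W_B^m(H)]^{1/2}+3r_B .$$

By (4.1) and (4.2) applied to a point charge, $(g_x-\bar g_B)^2\le K\mathcal E_B(g)/d(x)$ on $\bar B$. Lemma 5 then gives

$$W_B^\mu(g-\bar g_B)\le K't_B\,\mathcal E_B(g)\le K'\eta\,\mathcal E_B(g).$$

Also $\sum_BW_B^\mu(C_0f)\le(f,C_0f)$. Hence $\sum r_B^2\le K'\eta L+KR^2/L$.

Collecting the terms and using (5.2), we obtain

$$2L\,\psi(h/\sqrt L)\le W^m(h)+(K_0\varepsilon+K\delta+K'\eta^{1/2})L+o(L).\tag{5.3}$$

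Here and below, $o(L)$ is uniform in $\mu$ and $f$, because $R$ is bounded.

### 5.2. Lower Bound on the Variance

By Lemma 1(a), we may replace $\mu$ by $\mu'$. Only good blocks now contain particles. Let $P_B$ be the law of the grounded block with profile $\mu'$, and let $E$ denote expectation under the product of these laws. The law of the whole gas is this product, reweighted by $e^{-\|\rho\|^2/2}$. Put $s_B'=s_B(\mu')$, $\kappa_B'=\kappa_B(\mu')$ and $q_B=\rho(B)$.

**Estimates on the blocks.** The Schwarz inequality gives, for any $\tau'$ supported in $B$ where $m'>0$,

$$\frac{\tau'(B)^2}{\kappa_B(m')}\le(\tau',C_0\tau')+\sum\frac{\tau'^2}{m'}.\tag{5.4}$$

Take $\tau'=\nu_B$ and $m'=\mu'$. With (4.4) and (4.6), this yields

$$\nu(B)\le K\kappa_B',\qquad\kappa_B'\le Ks_B'.\tag{5.5}$$

Next take $\tau'=\tau_B$. In an exposed block, use $m'=m$ and (4.7). In a shielded block, use $m'=c\mu'$, together with (4.4) and $\tau^2/\mu'\le3\delta\nu$. The sum is

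$$\sum_{B\text{ good}}\frac{\tau(B)^2}{s_B'}\le(1+\varepsilon)\sum_BW_B^m(H)+K\delta L.\tag{5.6}$$

A Gaussian field of covariance $D$ is almost surely harmonic off $\Gamma$. Averaging (4.9) over such a field, and using (3.3) and (4.1), gives

$$T_B:=E\|\rho_B\|^2\le K't_B\le K'\eta\min(1,\nu(B)).\tag{5.7}$$

For $B\ne B'$, put $J_{BB'}^2=E(\rho_B,D\rho_{B'})^2$. Applying (4.9) in each variable gives

$$J_{BB'}^2\le K'\sum_{x\in\bar B,\;y\in\bar B'}\lambda_x\lambda_yD(x,y)^2 .$$

For neighboring blocks this is at most $K't_Bt_{B'}\le K'$. For other pairs it is at most $K'\lambda(\bar B)\lambda(\bar B')/\operatorname{dist}(\bar B,\bar B')^2$. Therefore

$$\sum_{B\ne B'}[\nu(B)\nu(B')]^{1/2}J_{BB'}\le K'\Big[\sum\nu+(\lambda,C\lambda)\Big]\le K'L.\tag{5.8}$$

**A truncated block charge.** Let $\alpha=\eta^{1/2}$, with $\eta$ so small that $T_B\le\alpha$. Define

$$X_B=q_B\,1_{\{\|\rho_B\|^2\le\alpha\}},\qquad x_B=EX_B^2,\qquad p_B=E[X_B\rho_B].$$

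The distribution $p_B$ has total charge $x_B$.

Applying (4.5) to the constant $(4+\kappa_B')^{-1/2}$ gives $Eq_B^4\le48\kappa_B'(4+\kappa_B')$. By the Schwarz and Markov inequalities, (5.5) and (5.7),

$$0\le s_B'-x_B\le(Eq_B^4\,T_B/\alpha)^{1/2}\le K'\eta^{1/4}s_B'.\tag{5.9}$$

Put $\gamma_B=\tau(B)/x_B$. For small $\eta$, (5.1), (5.5) and (5.9) give

$$\gamma_B^2x_B\le K\nu(B).\tag{5.10}$$

**The trial observable.** Let $\zeta_B$ be the factor by which $Ee^{-\|\rho\|^2/2}$ changes when the block $B$ is removed. Let $\zeta_{BB'}$ be the factor for the removal of two blocks. Then

$$1\le\zeta_B\le e^{\alpha/2},\qquad1\le\zeta_{BB'}\le e^\alpha.\tag{5.11}$$

For the lower bounds, write $Ee^{-\|\rho\|^2/2}=\mathbb E\prod_B\hat P_B(\omega)$, with $\omega$ of covariance $D$, and use $0<\hat P_B\le1$. The upper bounds follow from Jensen's inequality, since the removed charges have mean zero and $T_B\le\alpha$.

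Define

$$Y_B=\zeta_B^{-1}X_B\exp\big[\tfrac12\|\rho\|^2-\tfrac12\|\rho-\rho_B\|^2\big].$$

The exponential switches off the part of the interaction $D$ which involves $B$. After this change, $\rho_B$ has the law $P_B$ and is independent of the other charges. Since $X_B$ is odd,

$$\langle Y_B\,(\rho,h)\rangle=(p_B,h).$$

In $\langle Y_B^2\rangle$, one exponential factor remains. Its average over the other charges is at most $e^{\|\rho_B\|^2}$, by (3.4) with $H=0$. Thus

$$\langle Y_B^2\rangle\le e^\alpha x_B .$$

For $B\ne B'$, the same cancellation and oddness give the exact formula

$$\langle Y_BY_{B'}\rangle=\frac{\zeta_{BB'}}{\zeta_B\zeta_{B'}}\,E\big[X_BX_{B'}\sinh(\rho_B,D\rho_{B'})\big].$$

The argument of the hyperbolic sine is at most $\alpha$ in modulus wherever $X_BX_{B'}\ne0$. With (5.11), this implies

$$|\langle Y_BY_{B'}\rangle-(p_B,Dp_{B'})|\le K\alpha\,(x_Bx_{B'})^{1/2}J_{BB'}.$$

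Now take $Y=\sum\gamma_BY_B$ and $p=\sum\gamma_Bp_B$. We use $S(h)\ge2\langle Y(\rho,h)\rangle-\langle Y^2\rangle$, together with (5.8) and (5.10). This gives

$$S(h)\ge2(p,h)-\|p\|^2-e^\alpha\sum_{B\text{ good}}\frac{\tau(B)^2}{x_B}-K'\alpha L.\tag{5.12}$$

**Replacing $p$ by $\tau$.** These two distributions have the same total charge in every good block. In such a block,

$$\|\gamma_Bp_B\|^2\le\gamma_B^2x_BT_B\le K'\eta\,\nu(B),\qquad\|\tau_B\|^2\le K\nu(B)t_B\le K\eta\,\nu(B).$$

So (4.3) bounds the squared norm of the good part of $p-\tau$ by $K'\eta L$. The part of $\tau$ in the bad blocks has squared norm at most $K\eta L$, by Lemma 4 and $C\nu\le K$. Hence $\|p-\tau\|^2\le K'\eta L$.

Write $h=Df+C_0f$. We have $\|f\|^2,\|\tau\|^2\le KL$. By (3.3) and (5.10), both $|(p,C_0f)|$ and $|(\tau,C_0f)|$ are at most $KR$. Thus replacing $p$ by $\tau$ in (5.12) costs at most $K'\eta^{1/2}L+KR$.

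Inserting (5.6), (5.9) and (5.2), we obtain

$$S(h)\ge W^m(h)-(K_0\varepsilon+K\delta+K'\eta^{1/4})L-o(L).\tag{5.13}$$

In (5.3) and (5.13), choose $\delta$, then $\eta$, then $L_0$, so that the errors are at most $(K_0+1)\varepsilon L$. Since $K_0$ does not depend on $\varepsilon$, Theorem 1 follows. ∎

## 6. CONDUCTORS AND GRAINS

### 6.1. Grounded Conductor

We prove Theorem 2. If $u=g$ near $\Omega$, then $u_L=g_L$ on $\Lambda$ for large $L$. By Lemma 1(c) and (3.3), for all $t\ne0$,

$$S(g_L)\le2t^{-2}\psi(tg_L)\le\mathcal E(u_L),\qquad\frac{\beta\,\mathcal E(u_L)}L\to\frac1{4\pi}\int|\nabla u|^2 .$$

It remains to show that $\liminf\beta S(g_L)/L\ge\mathcal D(g)$.

We use a standard fact of potential theory.$^{(23,24)}$ Let $\sigma$ be the balayage of $-\Delta g/4\pi$ onto $\Omega$. It is a difference of two positive measures of finite energy on $\Omega$, and

$$\mathcal D(g)=\int g\,d\sigma=\iint\frac{d\sigma(\mathbf r)\,d\sigma(\mathbf r')}{|\mathbf r-\mathbf r'|}.$$

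Let $[L\mathbf r]$ be a site nearest to $L\mathbf r$. In Lemma 2, take for $\tau$ the image of $L\sigma/\beta$ under $\mathbf r\mapsto[L\mathbf r]$. The quadratic terms of (3.5) have the kernel $M(x,y)=\sinh C(x,y)+3e^{2a}\delta_{xy}/\mu_0$.

The function $LM([L\mathbf r],[L\mathbf r'])$ is bounded by a constant times $1/|\mathbf r-\mathbf r'|$. Off the diagonal, which has zero measure, it tends to $\beta/|\mathbf r-\mathbf r'|$. Dominated convergence gives $\liminf\beta S(g_L)/L\ge2\mathcal D(g)-\mathcal D(g)$. ∎

To obtain the potential, let $f\in C_c^\infty$, and let $g$ be its Newtonian potential. By Taylor's formula, the lattice potential of $L^{-2}f(x/L)$ differs from $g_L$ by a function of energy $o(L)$. By (3.3), this difference is negligible. We may also cut $g$ off away from $\Omega$. Therefore the smeared field $\sqrt L\,\phi(L\mathbf r)$ converges in law to a Gaussian field with

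$$\beta\langle\phi(\mathbf r)\phi(\mathbf r')\rangle=\frac1{|\mathbf r-\mathbf r'|}-G(\mathbf r,\mathbf r').\tag{6.1}$$

Here $G$ is the Dirichlet Green function of the complement of $\Omega$, extended by zero. This is the grounded form of Eqs. (2.4), (3.1) and (3.2) of ref. 1.

If $\Omega$ is a smooth solid body, the minimizer in $\mathcal D(g)$ equals $g$ inside and is harmonic outside. For test functions with disjoint supports, Green's formula gives

$$\frac\beta L\big\langle(\rho,g_{1,L})(\rho,g_{2,L})\big\rangle\to-\frac1{(4\pi)^2}\iint_{\partial\Omega\times\partial\Omega}g_1(\mathbf r)\,g_2(\mathbf r')\,\frac{\partial^2G}{\partial n\,\partial n'} .$$

This is the surface charge formula (4.3) of ref. 1. Theorem 2 itself needs no smoothness. It also covers open surfaces, corners and fractals, and it shows that a set of zero capacity is invisible on this scale.

### 6.2. Insulated Conductor

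We prove Theorem 3. We first show that

$$\langle e^{i\theta q}\rangle\le\exp\big[-e^{-a}c_0L\theta^2/2\pi^2\big],\qquad|\theta|\le\pi.\tag{6.2}$$

Let $\tau$ be the maximizer for $W^\mu(1)$. Then $0\le\tau\le\mu$, $C\tau\le1$ and $\tau(\Lambda)=W^\mu(1)\ge c_0L$. By Lemma 1(a), we may replace $\mu$ by $\mu''=e^{-a/2}\tau$. Put $N=e^{-a}\tau(\Lambda)$.

Jensen's inequality gives $Z(0)\ge e^N$. The variable $X=\sum\mu''\cos(\xi+\theta)$ has mean $N\cos\theta$, and its gradient obeys $(\nabla X,C\nabla X)\le(\mu'',C\mu'')\le N$. The Gaussian concentration inequality gives $Z(i\theta)=\mathbb Ee^X\le e^{N\cos\theta+N/2}$.

Hence $\langle e^{i\theta q}\rangle\le e^{-N/2}$ for $\pi/2\le|\theta|\le\pi$. For smaller $\theta\ne0$, choose $n$ with $2^n|\theta|$ in that range, and iterate Lemma 1(c). This proves (6.2).

Since $q$ is an integer,

$$\big\langle e^{(\rho,h)/\sqrt L}\,1_{q=0}\big\rangle=\frac1{2\pi\sqrt L}\int_{-\pi\sqrt L}^{\pi\sqrt L}\big\langle e^{[(\rho,h)+itq]/\sqrt L}\big\rangle\,dt .$$

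On $\Lambda$, the constant $1$ equals $g_L$ for a fixed $g\in C_c^\infty$, and $|\mathcal Lg_L|$ is bounded by a constant times $F$. Along any subsequence on which the covariances converge, Theorem 1 therefore gives a joint Gaussian limit for $((\rho,h),q)/\sqrt L$. The bound (3.3) gives uniform integrability, so the integrand converges pointwise. By Lemma 1(b) and (6.2), it is dominated by a fixed Gaussian in $t$. Performing the limiting integral and dividing by the case $h=0$ proves Theorem 3. ∎

Suppose $\Omega$ has capacitance $\mathcal C>0$ and equilibrium potential $U$. Theorem 3 then subtracts $U(\mathbf r)U(\mathbf r')/\mathcal C$ from (6.1). Inside a solid body, the covariance becomes $1/|\mathbf r-\mathbf r'|-1/\mathcal C$, as predicted in ref. 1.

### 6.3. Array of Grains

Let $\mu=\mu_0$ on a set of sites whose mutual distances tend to infinity with $L$, and $\mu=0$ elsewhere. One such site with self-interaction $a$ has the charge variance

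$$s(a)=\frac{\sum_nn^2I_n(\mu_0)e^{-an^2/2}}{\sum_nI_n(\mu_0)e^{-an^2/2}},$$

where $I_n$ is the modified Bessel function. In Theorem 1 one may then take, at each of these sites,

$$m=m_*,\qquad\frac1{m_*}=\frac1{s(a)}-a.\tag{6.3}$$

To see this, note that $0<m_*\le\mu_0$ by (3.3), and decrease $c$ if necessary. For large $L$, a nonempty block contains one active site $x$. If the block is good, then $1/d(x)\le\eta$, so $C_0(x,x)=a-O(\eta)$. Both $\kappa_B(m_*)$ and $s_B(\mu)$ therefore tend to $s(a)$ as $\eta\to0$, and (4.7) holds.

With a spacing of order $L^{2/3}$ in a region of size $L$, there are of order $L$ grains. This is the critical regime of Cioranescu and Murat,$^{(19)}$ in which a linear medium screens only partially. At low temperature, $m_*$ is exponentially small in $\beta$, because the charge of a grain is quantized. Neither macroscopic electrostatics nor the Debye–Hückel choice $m=\mu$ then gives the covariance, yet the potential is Gaussian.

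## 7. CONCLUSION

For the three-dimensional two-component lattice gas, the Gaussian law of the potential holds at every temperature and in every geometry. Screening determines only the covariance. For a macroscopic object this covariance is the universal one of ref. 1, while for finely divided matter it retains microscopic information through the coefficient $m$.

The proof uses the lattice, the charge symmetry and the absence of hard cores. It does not cover the one-component plasma or asymmetric electrolytes. It controls smeared observables, and it does not give the pointwise decay of the charge correlations at a microscopic distance from a wall. We have not obtained a useful rate of convergence in Theorem 1.
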